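# Resolutions of Symmetric Powers in Arbitrary Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We resolve the linear quotient singularities $(\mathbb A^m)^n/S_n$ for all $m$ and $n$ in every characteristic. The resolution is projective, and it is the fiber of a single scheme that is smooth over $\mathbb Z$. It comes from a moduli stack of towers of dilatations of the affine line. The stability condition excludes pullbacks by polynomials, and this removes all wild stabilizers. We deduce local uniformization for the symmetric powers of all smooth quasi-projective varieties. In characteristic different from $2$, we obtain a projective resolution of every symmetric power of every smooth projective variety.

## 1. Introduction

Fix an algebraically closed field $k$ of characteristic $p>0$, and let the symmetric group $S_n$ permute the factors of $(\mathbb A^m)^n$. The quotient
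$$\operatorname{Sym}^n\mathbb A^m=(\mathbb A^m)^n/S_n$$
is the étale local model for the symmetric powers of smooth $m$-folds. It is a wild quotient when $n\ge p$, and its Sylow $p$-subgroups are products of iterated wreath products. In this paper, a *resolution* is a projective birational morphism from a smooth scheme.

Few wild quotients of large dimension are known to have a resolution. Fan and Li [FL] reduce linear $\mathbb Z/p$-quotients to tame quotient singularities by one weighted blowup, and they determine which ones have a projective crepant resolution. Posva, Rösler and Yasuda [PRY] treat linear $\alpha_p$-quotients. For symmetric powers, the Hilbert scheme gives a resolution when $m\le2$ [Fo] or $n\le3$, and the case $n<p$ is tame [Bu]. The general results of Cossart and Piltant [CP] and of Perry and Schreieder [PS] require, respectively, dimension at most three and a characteristic that is large compared with the dimension. Yasuda [Ya] proved that permutation quotients are canonical without constructing a resolution.

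Our first result has no restriction on $m$, $n$ or $p$.

**Theorem 1.1.** *For all $m,n\ge1$, there are a smooth $\mathbb Z$-scheme $R$ and a projective morphism*
$$R\longrightarrow\operatorname{Sym}^n\mathbb A^m_{\mathbb Z}$$
*that is an isomorphism over the open set $U$ of cycles whose $n$ points have distinct first coordinates. The set $U$ is dense in every fiber of $R\to\operatorname{Spec}\mathbb Z$. In particular, $(\mathbb A^m)^n/S_n$ has a resolution over every field.*

The compactifications of Fulton and MacPherson [FM] and of Ulyanov [Ul] separate colliding points by magnifying them on screens. In characteristic $p$, the configuration on a screen can be invariant under translations, and this creates wild stabilizers. We use screens of dimension one, on which such a configuration is a pullback by an additive polynomial. We then forbid pullbacks by *all* polynomials of degree at least two, and in exchange we allow nonreduced screens. Lüroth's theorem shows that this exchange is unambiguous. The result is the following model.

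**Theorem 1.2.** *There is an algebraic stack $M_n$, smooth over $\mathbb Z$ and proper over $\operatorname{Sym}^n\mathbb A^m_{\mathbb Z}$, that is isomorphic to $U$ over $U$ and in which $U$ is fiberwise dense. Its stabilizers are finite and diagonalizable, and its coarse space is projective over $\operatorname{Sym}^n\mathbb A^m_{\mathbb Z}$.*

The construction is étale local in a suitable sense, so it extends to other varieties.

**Theorem 1.3.** *Let $X$ be a smooth quasi-projective variety over $k$. Then $\operatorname{Sym}^nX$ has a resolution for every $n$ if one of the following holds:*

1. *$X$ has a smooth morphism to a smooth curve;*
2. *$X$ is projective and $p\ne2$.*

**Corollary 1.4.** *For every smooth quasi-projective variety $X$ over $k$, the variety $\operatorname{Sym}^nX$ is covered by open sets that have resolutions. In particular, every valuation with a center on $\operatorname{Sym}^nX$ admits local uniformization.*

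Our resolutions also modify part of the smooth locus. We do not claim that they are log resolutions. The hypothesis $p\ne2$ is used only to choose a pencil on $X$.

Several ingredients have earlier sources. Screens and levels come from [FM, Ul]. The groupoid in Section 2.1 is a weighted algebraic version of Connes's tangent groupoid, and the expansions in Section 3.3 are modeled on MacLane's key polynomials [Ma]. The role of Lüroth's theorem was suggested by the study of common composites in [BWZ]. Section 6.2 uses logarithmic expansions in the manner of [MR].

Section 2 constructs the stack of towers. Section 3 defines stability and gives charts at the boundary. Section 4 proves properness. Section 5 proves projectivity and completes Theorems 1.1 and 1.2. Section 6 treats general varieties.

## 2. Basic construction and conventions

Fix a positive integer $\nu$ divisible by $1,\dots,n$. We keep the same $\nu$ when $n$ is replaced by a smaller integer. Let $F$ be a finite disjoint union of copies of $\mathbb A^{m-1}_{\mathbb Z}$. Until Section 6, we put $X=\mathbb A^1\times F$, with coordinate $x$ on the first factor.

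The letter $O$ denotes a valuation ring with algebraically closed fraction field $K$, maximal ideal $\mathfrak m$ and residue field $\kappa$. Such a ring is strictly henselian. We allow $O=K$.

### 2.1. Dilatations

A *curve* over $S$ is an affine, flat, finitely presented $S$-scheme $W$ whose fibers are Cohen–Macaulay of pure dimension one. The fibers may be empty or nonreduced. A *divisor* on $W$ is a relative effective Cartier divisor that is finite over $S$. Divisors form an open subscheme of the Hilbert scheme, and it is smooth over $S$ because local equations lift.

A *center* is a divisor $C$ of degree at most $n$ with a decomposition $C=C^1\sqcup\dots\sqcup C^n$. The points of $C^\ell$ are said to have *mass* $\ell$. Given a function $\varepsilon$ on $S$, the *dilatation* $W^+\to W$ is defined near $C^\ell$ by
$$g=\varepsilon^{\nu/\ell}x', \tag{2.1}$$
where $g$ is an equation of $C$. Intrinsically, $x'$ is a fiber coordinate on $\mathcal O(C)$. Away from $C$, the equation inverts $\varepsilon$, so these pieces glue to a curve over $S$. It equals $W$ where $\varepsilon$ is invertible, and it is the total space of $\mathcal O(C)|_C$ where $\varepsilon=0$.

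We now identify centers that give the same dilatation. Let $D\to S$ be the smooth scheme of centers. It is surjective, since the empty center is allowed. Let
$$\Gamma\longrightarrow D\times_SD\times\mathbb A^1_\varepsilon$$
be the affine blowup imposing the congruences $C^\ell\equiv C'^\ell\pmod{\varepsilon^{\nu/\ell}}$. Near the diagonal, it is given by equations $t'-t=\varepsilon^{\nu/\ell}\tau$, where $t$ runs through étale coordinates on the scheme of the divisors $C^\ell$. Away from the diagonal, $\varepsilon$ is inverted.

Both projections $\Gamma\to D\times\mathbb A^1$ are smooth. By the universal property of affine blowups, $\Gamma$ is a groupoid, and it acts on the universal dilatation: replacing $g$ by $g+\varepsilon^{\nu/\ell}h$ replaces $x'$ by $x'+h$. The quotient stack
$$[D\times\mathbb A^1/\Gamma]\longrightarrow S\times\mathbb A^1$$
is smooth and has affine diagonal. It is an isomorphism over $\varepsilon\ne0$. Over $\varepsilon=0$, it classifies a center $C$ together with a torsor under $\mathcal O(C)|_C$, and this torsor is $W^+$. The construction commutes with base change, so $S$ may be an algebraic stack.

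### 2.2. Towers

A *tower* of *weight* $n$ over $S$ consists of the following data:

- parameters $\varepsilon_1,\dots,\varepsilon_r\in\mathcal O(S)$;
- curves $W_0=\mathbb A^1_S,W_1,\dots,W_r$, where $W_j$ is the dilatation of $W_{j-1}$ along a center $C_j$ with parameter $\varepsilon_j$;
- a divisor $Z$ of degree $n$ on $W_r$, and a morphism $y\colon Z\to F$.

We put $C_{r+1}=Z$ and give its points mass one.

Where $\varepsilon_j=0$, all later curves and divisors are flat over $C_j$, by the Cohen–Macaulay property. We require that $Z\to C_j$ then have degree $\ell$ over $C_j^\ell$. This is an open condition.

Iterating Section 2.1 gives an algebraic stack $\mathfrak T^r$ of towers. It is of finite type and smooth over $\mathbb A^r_{\mathbb Z}$, and it has affine diagonal. The torus $\mathbb G_m^r$ acts by rescaling the parameters. Two towers are *isomorphic* if they are isomorphic in $[\mathfrak T^r/\mathbb G_m^r]$. The cycle of $Z\to X$ defines a morphism from this quotient to $\operatorname{Sym}^nX$.

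Suppose that $\varepsilon_j=0$ on $S$ and that $c$ is a section of $C_j$. The fiber of $W_j$ over $c$ is an affine line. The later data restrict to a tower on this line, whose weight is the mass of $c$. We call this tower the *screen* at $c$.

### 2.3. Equations of divisors

**Lemma 2.1.** *Let $S$ be strictly henselian, with $\varepsilon$ vanishing at the closed point, and let $D$ be a divisor on $W^+$. Let $c$ be a closed point of $C^\ell$, put $E=\varepsilon^{\nu/\ell}$, and let $d$ be the degree of the fiber of $D$ over $c$. Over the henselization $A$ of $W$ at $c$, the divisor $D$ has an equation*
$$x'^d+a_1x'^{d-1}+\dots+a_d,\qquad a_i\in A.$$
*The expressions $g^d+a_1Eg^{d-1}+\dots+a_dE^d$, for the various $c$, define a divisor on $W$ that agrees with $D$ where $\varepsilon$ is invertible.*

*Proof.* The part of $D$ over $c$ is a finite $A$-scheme. By Nakayama's lemma, its ring is generated by $1,x',\dots,x'^{d-1}$. This gives a monic polynomial vanishing on it. In the closed fiber, both its zero scheme and $D$ are flat of degree $d$ over $C$, so they coincide. Since $D$ is flat over $S$, Nakayama's lemma gives equality over $S$. The second expression is $E^d$ times the first, and it reduces to $g^d$ on the closed fiber. ∎

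Let $f$ be the monic polynomial of degree $n$ that defines the image of the cycle $Z$ in $\mathbb A^1$.

**Lemma 2.2.** *There are functions $u_j$ on $W_j$ with $u_0=f$ and $u_{j-1}=\varepsilon_j^\nu u_j$. Each $u_j$ defines a divisor. This divisor is $Z$ if $j=r$, and it is $\sum_\ell\ell C_{j+1}^\ell$ if $\varepsilon_{j+1}=0$. For a tower over $O$ with $\varepsilon_1\cdots\varepsilon_j\ne0$, the following hold.*

1. *$W_j(O)=\{x\in K:|f(x)|\le|\varepsilon_1\cdots\varepsilon_j|^\nu\}$.*
2. *Let $D$ be a divisor on $W_j$ whose generic fiber is defined by a polynomial $P$. Along each connected component of the closed fiber, $P$ is a constant in $K^\times$ times an equation of $D$.*

*Proof.* We construct $u_j$ on a smooth atlas, where the parameters are nonzerodivisors. Push $Z$ down the tower by Lemma 2.1. Here $d=\ell$, so each step multiplies the equation by $E^\ell=\varepsilon_j^\nu$. This proves the first assertions. The same procedure applied to $D$ proves (2).

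In (1), the regularity of $u_j$ gives one inclusion. For the other, we may assume $\varepsilon_j\in\mathfrak m$. Take a point of $W_{j-1}(O)$ that does not lift to $W_j$. If its reduction lies outside $C_j$, then $|u_{j-1}|=1$. Otherwise $|g|>|E|$, and Lemma 2.1 gives $|u_{j-1}|=|g|^\ell$. In both cases $|u_{j-1}|>|\varepsilon_j|^\nu$. Induction on $j$ finishes the proof. ∎

### 2.4. Trivial levels

Consider a tower over $O$. The level $j$ is *active* if $\varepsilon_j\in\mathfrak m$. Inactive levels do not change the curve, and we omit them freely. The *degree* of a tower is the degree of its first active center, or of $Z$ if there is no active level.

The degrees of the active centers are nondecreasing. An active level is *trivial* if its center has the same degree as the next active center, or as $Z$ if it is the last active level. There are two ways to create a trivial level.

- A level with parameter $\varepsilon'\varepsilon''$ can be *split* into a level with parameter $\varepsilon'$, followed by a level with center $x'=0$ and parameter $\varepsilon''$.
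- A level with center $Z$ can be *appended* at the end, the new divisor being $x'=0$.

By the case $d=1$ of Lemma 2.1, every trivial level arises in one of these ways. Deleting it forgets its curve and keeps the other curves.

Towers related by isomorphisms and by these operations are *equivalent*. Each equivalence class contains a unique isomorphism class of *reduced* towers, meaning towers without trivial levels. The degree depends only on the equivalence class.

## 3. The boundary of the model

### 3.1. Primitive configurations

Let $Y$ be a smooth quasi-affine $\mathbb Z$-scheme of finite type. Let $H(Y)$ parametrize the pairs $(G,\varphi)$, where $G$ is a monic polynomial of degree between $1$ and $n$, and $\varphi\colon V(G)\to Y$ is a morphism. This is a smooth quasi-affine scheme. After choosing an immersion of $Y$ in an affine space, we represent $\varphi$ by a tuple $\Phi$ of polynomials of degree less than $\deg G$.

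For a monic polynomial $g$, put $g^*(G,\varphi)=(G\circ g,\varphi\circ g)$. A geometric point of $H(Y)$ is *primitive* if it is not such a pullback with $\deg g\ge2$.

**Lemma 3.1.**

1. *Every geometric point of $H(Y)$ has the form $g^*\eta$ with $\eta$ primitive. The point $\eta$ is unique up to translation, and the choice of $\eta$ determines $g$.*
2. *The primitive locus is open, and the translation group $\mathbb G_a$ acts freely on it. The quotient $P(Y)$ is a smooth quasi-affine scheme. Its part of degree one is $Y$.*

*Proof.* Work first over an algebraically closed field $\kappa$. The field $\kappa(G,\Phi)$ contains a nonconstant polynomial. By Lüroth's theorem, it equals $\kappa(g)$ for a monic polynomial $g$, unique up to an additive constant, and $\kappa(g)\cap\kappa[x]=\kappa[g]$. Hence $(G,\varphi)=g^*\eta$. The point $\eta$ lies in $H(Y)$ because $g$ is faithfully flat. In particular, $(G,\varphi)$ is primitive exactly when $\kappa(G,\Phi)=\kappa(x)$.

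The stabilizer of $(G,\varphi)$ is a finite subgroup scheme of $\mathbb G_a$. Its ring of invariants in $\kappa[x]$ is generated by a polynomial whose degree is the order of the subgroup, and this ring contains $G$ and $\Phi$. Thus primitive points have trivial stabilizer. This proves (1).

The map $(g,\eta)\mapsto g^*\eta$, normalized by $g(0)=0$, is proper. Indeed, suppose that $(G,\Phi)=g^*\eta$ is integral over a valuation ring. Then $g-g(\alpha)$ divides $G$ for a root $\alpha$ of $G$, so $g$ is integral. The $g$-adic expansion then shows that $\eta$ is integral. Therefore the primitive locus is open.

Translations act properly on monic polynomials, so $P(Y)$ is a smooth separated algebraic space. The coefficients of
$$\operatorname{Nm}_{\kappa[x]/\kappa[G]}\Bigl(T-\sum_aT_a\Phi_a\Bigr)$$
are given by universal polynomials, and they define a morphism from $P(Y)$ to an affine space. They determine the image of the map $(G,\Phi)$, which is the normalization map of that image. They therefore determine $(G,\Phi)$ up to translations and finitely many rescalings of $x$. The morphism is quasi-finite, so $P(Y)$ is quasi-affine by Zariski's main theorem. ∎

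Put $F_0=F$ and $F_{r+1}=P(F_r)$.

### 3.2. Stable towers

A tower can be pulled back by a finite map $g\colon\mathbb A^1\to\mathbb A^1$. A tower over an algebraically closed field is *primitive* if it is not isomorphic to a pullback with $\deg g\ge2$. It is *stable* if all its screens are primitive. Stability imposes no primitivity condition on the tower itself. A tower over $O$ is stable if its closed fiber is stable.

**Proposition 3.2.** *In the fiber of $\mathfrak T^r$ over $\varepsilon_1=\dots=\varepsilon_r=0$, the stable locus is open. It is represented by an open and closed subscheme of $H(F_r)$. This identification is compatible with pullback by monic polynomials, and hence with primitivity.*

*Proof.* For $r=0$ this is the definition. In general, let $G$ be the monic equation of $C_1$. It trivializes $\mathcal O(C_1)$, so $W_1$ is a $\mathbb G_a$-torsor over $C_1$. The remaining data form a tower over $C_1$ on this torsor, and they determine the masses. Thus a tower is the same as $G$ together with a morphism from $V(G)$ to the stack of towers of length $r-1$ modulo translation.

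The tower is stable exactly when this morphism takes values in the stable primitive locus. By induction and Lemma 3.1, that locus is $F_r$. Each step commutes with pullback by a monic polynomial. ∎

We call the resulting pair $(G,\varphi)$ the *pattern* of a stable tower. Splitting or appending a level corresponds to the inclusion of $Y$ as the degree one part of $P(Y)$. Hence stability and primitivity depend only on the equivalence class.

A stable tower is *stationary* if the pattern of its closed fiber is $((x-c)^q,\text{constant})$ for some $c$ and $q$. This also depends only on the equivalence class. A primitive tower of degree at least two is not stationary.

In a reduced tower, the degrees of the active centers are strictly increasing and lie between $1$ and $n-1$. We may therefore number each active level by the degree of its center. Define
$$M_n\subset[\mathfrak T^{n-1}/\mathbb G_m^{n-1}]$$
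to be the set of stable points such that $\deg C_j=j$ whenever $\varepsilon_j=0$. The degree condition is open. We prove in Section 4 that stability is open as well.

### 3.3. Charts

Let $\eta$ be a stable primitive tower over $\kappa$, of weight $\ell$, with $r$ levels and all parameters zero. The points of $C_1,\dots,C_{r+1}$, together with a root, form a tree. For a vertex $w$ with parent $v$, let $q_w$ be the multiplicity of $w$ on the line over $v$, and let $\ell_w$ be its mass. Attach a variable $x_v$ to each vertex that is not a leaf, and write $x'$ for the variable of the root.

A polynomial is *standard for $w$* if it involves only the variables of the proper ancestors $v$ of $w$, and has degree less than $q_{v'}$ in $x_v$. Here $v'$ is the vertex following $v$ on the path to $w$. An *expansion* consists of polynomials
$$g_w=x_v^{q_w}+(\text{standard for }w),\qquad v\text{ the parent of }w,$$
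together with a tuple $y_w$ of $m-1$ standard polynomials for each leaf $w$. The component of $F$ attached to each leaf is kept fixed.

An expansion and parameters $\varepsilon_j$ define a tower by the equations
$$g_w=\varepsilon_j^{\nu/\ell_w}x_w\quad(w\text{ of depth }j\le r),\qquad g_w=0,\ \ y=y_w\quad(w\text{ a leaf}).$$
Each $V(g_w)$ is finite free, with the standard monomials as a basis. We only need the open condition that the divisors at each level be disjoint.

The tower $\eta$ has an expansion: trivialize the successive torsors and take monic equations of the divisors. Both choices lift through Artinian thickenings. Hence the affine space of expansions with zero parameters maps smoothly to $H(F_r)$ near the chosen expansion. We can therefore choose an affine subspace $\Sigma\simeq\mathbb A^d_O$ of the space of expansions over $O$ such that its origin reduces to $\eta$ and
$$\Sigma_\kappa\longrightarrow F_{r+1}\otimes\kappa$$
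is étale at the origin.

Now let $q\ell=n$. The *chart of $\eta$* has coordinates $(g,\varphi,e,\varepsilon)$. Here $g$ is monic of degree $q$ in $x$, and $\varphi$ is a $d$-tuple of polynomials in $x$ of degree less than $q$. The associated tower has first level
$$g(x)=e^{\nu/\ell}x',$$
and its later levels are given by the expansion $\varphi(x)\in\Sigma$ with parameters $\varepsilon=(\varepsilon_1,\dots,\varepsilon_r)$.

**Proposition 3.3.** *Consider points of the chart over $\kappa$ with $\varepsilon=0$.*

1. *The map to $\mathfrak T^{r+1}_O$ is étale at the points with $e=0$, $g=x^q$ and $\varphi(0)=0$.*
2. *The map from the locus $e=1$ to $\mathfrak T^r_O$ is étale at the points with $\varphi=0$. The image of such a point is $g^*\eta$.*

*Proof.* Source and target are smooth over the space of parameters, so it suffices to consider the fibers. In (1), the map on fibers is $H(\Sigma)\to H(F_{r+1})$ in degree $q$. It is étale at the given points by the choice of $\Sigma$.

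In (2), a tangent vector is an element of $T(\mathbb G_a\times\Sigma)\otimes\kappa[x]_{<q}$, where the first factor records the variation of $g$. It defines a first order family of towers on the $x'$-line, parametrized by $x$. Its image is the restriction of this family to the graph $x'=g(x)$. By Proposition 3.2, the differential is thus the composite
$$T(\mathbb G_a\times\Sigma)\otimes\kappa[x]_{<q}\longrightarrow T_\eta H(F_r)\otimes\kappa[x]_{<q}\longrightarrow T_{g^*\eta}H(F_r).$$
The first arrow is an isomorphism by the choice of $\Sigma$. The second sends $\tau\otimes x^i$ to $x^i\cdot(\tau\circ g)$, so it is injective by the uniqueness of $g$-adic expansions. Finally, $H(F_r)$ has dimension
$$\sum_c\operatorname{mult}_c(G)\,(1+\dim_{\varphi(c)}F_r)$$
at $(G,\varphi)$ in its fiber. Pullback multiplies this number by $q$, so the second arrow is bijective. ∎

## 4. Properness of the model

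### 4.1. Extension over a valuation ring

**Proposition 4.1.** *Let $Z\subset O$ consist of $n$ distinct points, and let $y\colon Z\to F(O)$ be a map. Up to equivalence, there is exactly one stable tower over $O$ with nonzero parameters and generic fiber $(Z,y)$.*

*Proof.* We use induction on $n$. For $n=1$, every level is trivial.

*Step 1: several residue classes.* Suppose that $Z$ meets more than one residue class. The centers of a tower decompose according to these classes, so the tower restricts to a tower for each part of $Z$. Conversely, given towers for the parts, split and append levels until they have the same parameters, and take the unions of the centers. Stability is checked screen by screen. The assertion follows by induction.

In general, place the origin at a point of $Z$. For a disc $B\supset Z$, a *tower on $B$* is a tower in a coordinate that identifies $B$ with $O$. Step 1 gives a unique stable tower on the smallest such disc $B_0$, and this tower is not stationary.

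Since $O^\times$ is divisible, the map $K^\times\to|K^\times|$ has a multiplicative section. We choose all parameters and all rescalings of $x$ in its image. We also fix a representative and a chart for each point of each $F_{r+1}(\kappa)$.

*Step 2: enlarging the disc.* Start with a reduced stable tower that is not stationary. Its closed fiber is $\bar g^*\eta$ for a unique chosen primitive $\eta$ and a unique monic $\bar g$, say of degree $q$. By Proposition 3.3(2) and Hensel's lemma, the tower comes from a unique $O$-point $(g,\varphi,1,\varepsilon)$ of the chart with $g\equiv\bar g$ and $\varphi\equiv0$.

For $0\ne s\in\mathfrak m$, consider
$$\bigl(s^qg(x/s),\ \varphi(x/s),\ e,\ \varepsilon\bigr),\qquad e^{\nu/\ell}=s^q. \tag{4.1}$$
As long as $\varphi(x/s)$ has integral coefficients, this is a tower for $(Z,y)$ on the disc enlarged by the factor $|s|^{-1}$. Its first screen is $\eta$, so it is stable. We call this family of towers a *segment*.

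If $\varphi$ is constant, the segment continues indefinitely, and its members other than the initial one are stationary. Otherwise, they are stationary until the last admissible value of $s$. At that value, the pattern of the closed fiber is $(x^q,\bar\varphi)$ with $\bar\varphi$ nonconstant. This tower is not stationary, and it is the pullback of a primitive tower by a polynomial of degree less than $q$. We pass to its reduced form and start a new segment.

Since $q$ decreases, finitely many segments starting from $B_0$ give a stable tower on every disc containing $Z$. We call this family the *path*. Its nonstationary members are exactly the initial points of its segments. This proves existence.

*Step 3: uniqueness.* Let $\xi$ be a reduced stable tower on a disc $B\ne B_0$, with coordinate $x$. We show that $\xi$ lies on the path, by descending induction on its degree $q$.

If $\xi$ has no level, let $|s|$ be the radius of $B_0$, and append a level with parameter $e$ such that $e^\nu=s^n$. Otherwise, put
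$$|s|=\max\bigl(\operatorname{radius}(B_0),\ |\varepsilon_1|^{\nu/n}\bigr),$$
and split the first level if necessary, so that the first parameter $e$ again satisfies $e^\nu=s^n$.

The first center is now supported at the origin of the closed fiber. Let $\eta$ be its screen. By Proposition 3.3(1), $\xi$ comes from an $O$-point $(g,\varphi,e,\varepsilon)$ of the chart of $\eta$, with $\varphi(0)\equiv0$. The roots of $g$ belong to $W_1(O)$, which is the disc $|x|\le|s|$ by Lemma 2.2(1). Hence
$$\bigl(s^{-q}g(sx),\ \varphi(sx),\ 1,\ \varepsilon\bigr) \tag{4.2}$$
is an $O$-point of the chart, and $\varphi(sx)\equiv0$. It defines a reduced stable tower $\xi'$ on this smaller disc. The closed fiber of $\xi'$ is a pullback of $\eta$.

If the smaller disc is $B_0$, then $\xi'$ is the initial point of the path. Otherwise no level was split or appended, so $\eta$ has degree at least two. Then $\xi'$ is not stationary and has degree greater than $q$. By induction it lies on the path, and so it is the initial point of a segment.

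In both cases, the segment starting from $\xi'$ uses the chart of $\eta$, by Lemma 3.1(1). By the uniqueness of lifts through an étale map, it starts from the point (4.2). Applying (4.1) to this point recovers $\xi$. ∎

### 4.2. Openness of stability

We use the valuative criteria in their refined form [St]. For a morphism of finite type between Noetherian algebraic stacks, with affine diagonal, separatedness and properness can be tested on the rings $O$ whose generic point maps to a given dense open substack of the source. We apply this to the locus $U$ of distinct $x$-coordinates. By Proposition 4.1, every open substack contained in the set $M_n$ is separated.

**Proposition 4.2.** *The set $M_n$ is open. The resulting stack is smooth over $\mathbb Z$, is proper over $\operatorname{Sym}^nX$, and has finite diagonalizable stabilizers.*

*Proof.* Assume the result for smaller weights. Let $M'_\ell\subset M_\ell$ be the subset where $\varepsilon_1\ne0$. For $\ell\ge2$, it consists of the towers of degree at least two.

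*Claim.* Let $2\le\ell\le n$, and suppose that $M'_\ell$ is open. If $\xi\in M'_\ell(O)$ has a primitive closed fiber, then its generic fiber is primitive.

Suppose instead that $\xi_K\simeq g^*\eta$, with $g$ monic of degree $q\ge2$. Normalize $g$ to vanish at a point of the cycle. Then all roots of $g$ are roots of $f$, so $g\in O[x]$. The cycle of $\eta$ is therefore integral, and $\eta$ extends over $O$ by the properness of $M_{\ell/q}$. The pullback of this extension is stable, because its screens are screens of $\eta$. After renumbering its levels, it lies in $M'_\ell(O)$. By separatedness it is isomorphic to $\xi$, so the closed fiber of $\xi$ is not primitive. This proves the claim.

By Proposition 3.2, the set $M_n$ is constructible. It remains to show that a tower over $O$ with closed fiber in $M_n$ has a stable generic fiber. Take a screen of the generic fiber, at a point of $C_j(K)=C_j(O)$. It extends to a screen over $O$, of some weight $\ell$, whose closed fiber is stable and primitive. Pass to its reduced form.

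If the generic fiber has degree one, it is primitive. If only the closed fiber has degree one, then the first center is a section and its parameter is nonzero. In that case $W_1$ is again an affine line, with the same generic fiber. We replace the screen by the tower on $W_1$, whose closed fiber is again stable and primitive. We may thus assume that the closed fiber lies in $M'_\ell$. The claim then gives the primitivity of the generic fiber, provided that $M'_\ell$ is open.

This proviso holds for $\ell<n$. All screens of a point of $M'_n$ have weight less than $n$, so $M'_n$ is open. The claim now applies to $\ell=n$ as well, and $M_n$ is open.

Smoothness follows from that of $\mathfrak T^{n-1}$, and properness follows from Proposition 4.1. The diagonal is affine and proper, hence finite. By Proposition 3.2, stable points have no automorphisms in $\mathfrak T^{n-1}$. The stabilizers of $M_n$ are therefore finite subgroup schemes of $\mathbb G_m^{n-1}$. ∎

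Passing to reduced forms and using separatedness gives the following consequence.

**Corollary 4.3.** *Two stable towers over $O$ with equivalent generic fibers have equivalent closed fibers.*

## 5. Projectivity of the model

Let $\Delta_j\subset M_n$ be the divisor $\varepsilon_j=0$, and put
$$L_j=\mathcal O(\Delta_1+\dots+\Delta_j),\qquad 0\le j\le n-1.$$
The function $u_j$ of Lemma 2.2 is a section of $L_j^{-\nu}$ on the universal curve $W_j$. We will show that $\sum_jN^jL_j$ is relatively ample for $N\gg0$.

### 5.1. Division of bounded polynomials

**Lemma 5.1.** *Let $K$ be algebraically closed with a rank one valuation. Let $G$ be monic and nonconstant, and let $\lambda\in|K^\times|$. If a polynomial $\Psi$ satisfies $|\Psi|\le1$ on $\{|G|\le\lambda\}$, then so does its remainder $\Phi$ modulo $G$.*

*Proof.* We may complete $K$. The given set is a finite disjoint union of closed discs $B$. Write $G=G_BG'$, where $G_B$ collects the roots in $B$. Then $|G'|$ is constant on $B$. Weierstrass division of $\Psi/G'$ by $G_B$ on $B$ gives a remainder $\Phi_B$ with
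$$\|\Phi_B\|_B\le\|G_B\|_B/\lambda.$$
Since $\deg\Phi_B<\deg G_B$, we have $|\Phi_B/G_B|\le1/\lambda$ at general points of $B$ and at all points outside $B$. Now $\Phi/G=\sum_B\Phi_B/G_B$. Thus $|\Phi|\le1$ at general points of every $B$, and therefore on all of $B$. ∎

### 5.2. Sections on subvarieties of the fibers

**Proposition 5.2.** *Let $Y$ be a normal proper variety of positive dimension over an algebraically closed field $k$ of any characteristic. Let $Y\to M_n$ be a generically finite morphism into the fiber over a $k$-point of $\operatorname{Sym}^nX$. Then, for some $i$, the bundle $L_i$ has positive Iitaka dimension on $Y$, and $L_l$ is torsion on $Y$ for all $l>i$.*

*Proof.* We replace $Y$ by finite normal covers whenever convenient. Let $K$ be an algebraic closure of $k(Y)$, and let $v$ range over the rank one valuations of $K$ that are trivial on $k$. Each $v$ gives a tower over $O_v$. Regularity of a rational section can be tested on these valuations.

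Call a level *persistent* if its parameter vanishes identically on $Y$. We also count $0$ as persistent, with the whole tower as its only screen. The persistent levels divide $\{0,\dots,n-1\}$ into intervals $[j,i]$, each beginning with a persistent level. We treat these intervals from last to first. Assume that

> $(*)$ for $l>i$, the bundle $L_l$ is torsion, and $\varepsilon_l$ has no zero on $Y$ unless $l$ is persistent.

We will prove that $L_i$ has nonnegative Iitaka dimension. We will also prove that, if this dimension is zero, then $(*)$ holds with $j-1$ in place of $i$, and the generic screens at level $j$ are defined over $k$. For $j=0$, the last statement contradicts $\dim Y>0$. The proposition follows from these assertions.

*Step 1: notation.* Trivialize $L_l$ for $l>i$, and choose a nonzero rational section $t$ of $L_i$. These choices trivialize $\mathcal O(\Delta_l)$ over $K$ for all $l>i$. For $j=0$, we take $t=\varepsilon_1\cdots\varepsilon_i$. At $v$, write $t$ as $a_v$ times a generator, and put $\lambda_v=|a_v|^\nu$.

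Fix a screen at level $j$ over $K$. It extends to a screen over each $O_v$, and we now write $W_i$ and $C=C_{i+1}$ for the data of this screen. Choose a coordinate $x$ over $K$ in which $h=t^\nu u_i$ is monic. For $j=0$ we keep the original coordinate, so that $h=f\in k[x]$. Lemma 2.2 gives
$$D_v:=W_i(O_v)=\{|h|_v\le\lambda_v\}.$$
Let $(G,\varphi)$ be the pattern of the screen over $K$, with polynomial representative $\Phi$. Decomposing by mass, we have
$$G=\prod_\ell G_\ell,\qquad h=\prod_\ell G_\ell^{\,\ell}.$$

We use two observations.

(A) *Suppose that $G/a_v^{\nu/\ell}$ is an equation of $C$ near $C^\ell$. Then each coordinate of $\varphi$ on $V(G_\ell)$ is the restriction of a polynomial bounded by $1$ on $D_v$.*

Indeed, our generic frame of $\mathcal O(\Delta_{i+1})$ is $a_v^{-1}$ times a generator. By (2.1), the hypothesis says that the fiber coordinate used to define $\varphi$ is integral and nondegenerate over $C^\ell$. By $(*)$, the later parameters are zero or units, and the later frames are generators. Hence $\varphi$ extends to a morphism from $C^\ell$ over $O_v$. If $i=n-1$, this is simply the morphism $y$. The coordinates of $\varphi$ then lift to the affine scheme $W_i$.

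(B) *Let $h'$ be monic and nonconstant. Suppose that a polynomial $Q$ is bounded by $1$ on $\{|h'|_v\le\lambda_v\}$ for every $v$. Write*
$$\operatorname{Nm}_{K[x]/K[h']}(T-Q)=\sum_{a,b}c_{ab}\,h'^aT^b.$$
*Then $c_{ab}t^{\nu a}$ is a regular section of $L_i^{\nu a}$ on a finite cover of $Y$. If $Q$ is nonconstant, then $c_{ab}\ne0$ for some $a>0$.*

Indeed, $\sum_ac_{ab}u^a$ is bounded by $1$ for $|u|_v\le\lambda_v$, so $|c_{ab}|_v\lambda_v^a\le1$. If only $a=0$ occurs, then $Q$ is algebraic over $K$ and hence constant.

*Step 2: existence of a section.* For $j=0$, the section $t$ is regular. For $j>0$, choose a screen of degree at least two. One exists because the generic tower is reduced.

Suppose that several masses occur on this screen. Let $E_\ell$ be the polynomial of degree less than $\deg h$ that is $1$ modulo $G_\ell^{\,\ell}$ and $0$ modulo the other factors of $h$. This idempotent is regular on $V(u_i)=\bigsqcup_\ell\ell C^\ell$, so it lifts to $W_i$. By Lemma 5.1, $E_\ell$ is bounded by $1$ on every $D_v$. It is nonconstant when the mass $\ell$ occurs, so (B) gives a nonzero section.

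Suppose that only one mass $\ell$ occurs. Then $h=G^\ell$, and Lemma 2.2(2) shows that the hypothesis of (A) holds. By Lemma 5.1, $\Phi$ is bounded by $1$ on every $D_v$. By primitivity, some coordinate of $\Phi$ is nonconstant. Again (B) gives a nonzero section.

*Step 3: constancy of the screens.* Assume from now on that $L_i$ has Iitaka dimension zero. After a finite cover, we can take $t$ to be a regular section. Then $\lambda_v\le1$, and all the coefficients $c_{ab}$ in (B) belong to $k$.

Consider any screen at level $j$. Let $\mathcal B$ be the integral closure of $k[h]$ in $K[x]$. Since $k$ is algebraically closed and $h$ is transcendental over $K$, the ring $\mathcal B\otimes_kK$ embeds in $K[x]$. Thus $\operatorname{Spec}\mathcal B$ is a normal affine curve that, over $K$, receives a finite map from the affine line. Consequently
$$\mathcal B=k[s]$$
for a polynomial $s$, which we may take to be monic.

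By (B), the idempotents $E_\ell$ lie in $\mathcal B$. Hence so does $G_\ell^{\,\ell}=\gcd(h,E_\ell-1)$, and so does $G_\ell$. Thus the $G_\ell$ are coprime monic polynomials in $s$ with coefficients in $k$.

At the roots of $G_\ell$, the other factors $G_{\ell'}$ take values in $k^\times$. By Lemma 2.2(2), they are therefore units near $C^\ell$. Since $h/a_v^\nu$ is an equation of $\ell C^\ell$ there, the hypothesis of (A) holds.

On the set $\{|G_\ell^{\,\ell}|_v\le\lambda_v\}$ we have $|s|_v\le1$, so this set is contained in $D_v$. By (A) and Lemma 5.1, the remainder of $\Phi$ modulo $G_\ell$ is bounded by $1$ on it. By (B) with $h'=G_\ell^{\,\ell}$, this remainder has its coordinates in $k[s]$. The Chinese remainder theorem shows that the same is true of $\Phi$.

If $j>0$, primitivity now forces $\deg s=1$. If $j=0$, we can take $s=x$. In either case the pattern is defined over $k$ in the coordinate $s$.

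*Step 4: absence of degeneration.* Fix $v$. The initial line of the screen over $O_v$ is the disc
$$\{|h|_v\le\mu_v\},\qquad\mu_v=\lambda_v\,|\varepsilon_{j+1}\cdots\varepsilon_i|_v^{-\nu}.$$
The number $\mu_v$ is the same for all screens at level $j$, and it equals $1$ if $j=0$. We construct a second stable tower on this disc, with an equivalent generic fiber.

- If $\mu_v=1$, take the constant tower given by Step 3.
- If $\mu_v>1$, precede the constant tower by a level with center $s=0$ that shrinks the disc to $|s|_v\le1$.
- If $\mu_v<1$, then $h$ has a single root $c\in k$, since the displayed set is a disc. Write $s=c+\sigma\tilde x$, where $\tilde x$ is a coordinate on the disc. Take the tower with zero parameters and pattern $(\tilde x^{\deg G},\Phi(c+\sigma\tilde x))$, where $\Phi$ is regarded as a tuple of polynomials in $s$.

In the last two cases the tower is stationary. By Corollary 4.3, all screens at level $j$ would then be stationary at $v$. This is impossible, because the tower at $v$ is reduced and stable, so one of these screens is primitive of degree at least two.

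Hence $\mu_v=1$, and Corollary 4.3 shows that every screen has the same degree at $v$ as over $K$. Summing over the screens, we find that the first active center after level $j$ at $v$ has degree $\deg C_{i+1}=i+1$. By the definition of $M_n$, the parameters $\varepsilon_{j+1},\dots,\varepsilon_i$ are units at $v$. It follows that $\lambda_v=1$ for every $v$. Thus $t$ has no zeros, and $L_j,\dots,L_i$ are torsion. This is the required form of $(*)$. ∎

### 5.3. Ampleness

**Proposition 5.3.** *For $N\gg0$, a positive power of $L(N)=\sum_{j=1}^{n-1}N^jL_j$ descends to a line bundle on the coarse space of $M_n$ that is ample over $\operatorname{Sym}^nX$.*

*Proof.* Call a rational class *effective* if a positive multiple has a nonzero section. Let $Y$ be as in Proposition 5.2, or a point. We claim that the rational span of the $L_l$ contains a class $A$ that is big on $Y$, and effective classes
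$$E_l=L_l+\sum_{l'>l}a_{ll'}L_{l'},\qquad 1\le l\le n-1.$$

We use induction on $\dim Y$, the case of a point being clear. Take $i$ as in Proposition 5.2. After modifying $Y$, a multiple of $L_i$ defines a fibration over a base of positive dimension, and this multiple dominates the pullback of an ample divisor. Apply the induction hypothesis to the normalized reduced geometric generic fiber. A class that is effective, or big, on this fiber becomes effective, or big, on $Y$ after adding a large multiple of $L_i$. This gives $A$ and the $E_l$ for $l<i$. For $l\ge i$, take $E_l=L_l$. The claim follows.

The coefficient of $E_l$ in $L(N)$ is a monic polynomial in $N$ of degree $l$. Hence, for all large $N$, the class $L(N)-A$ is a nonnegative combination of the fixed effective classes $E_l$.

Choose a finite surjection $P\to M_n$ from a scheme [EHKV, Theorem 2.7]. Let $P'\subset P$ be an integral closed subscheme. Apply the preceding paragraph to the components of the geometric generic fiber of $P'$ over its image in $\operatorname{Sym}^nX$. After a modification, $A$ is the sum of an ample and an effective class. Spreading out, we obtain a proper closed subset $P''\subset P'$ such that, for all large $N$, the class $L(N)$ is big on every subvariety of a fiber of $P'$ that is not contained in $P''$.

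By Noetherian induction, for large $N$ the class $L(N)$ is big on every subvariety of every fiber of $P$. It is then nef on the fibers, and ample by the Nakai–Moishezon criterion. A power of $L(N)$ descends to the coarse space because $M_n$ is tame. Ampleness descends along the finite surjection from $P$. ∎

*Proof of Theorem 1.2.* Take $F=\mathbb A^{m-1}$. Every active level of a reduced tower has a point of mass at least two, so the boundary of $M_n$ does not meet the preimage of $U$. Hence $M_n$ is isomorphic to $U$ over $U$. The stack is smooth over $[\mathbb A^{n-1}/\mathbb G_m^{n-1}]$, so $U$ is fiberwise dense. The other assertions are Propositions 4.2 and 5.3. ∎

*Proof of Theorem 1.1.* We use Bergh's destackification theorem [Be, Theorem 1.2]. It applies to a smooth stack of finite presentation over a quasi-compact base, with finite inertia and diagonalizable stabilizers. It gives a sequence of blowups in smooth centers and root constructions after which the coarse space is smooth over the base. The sequence is functorial for base change and for smooth stabilizer-preserving morphisms.

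Apply this theorem to $M_n$ over $\mathbb Z$, with empty boundary, and let $R$ be the final coarse space. Blowups induce projective morphisms of coarse spaces, and root constructions do not change them. By functoriality, the sequence is trivial over $U$. Thus $R$ has the required properties. ∎

## 6. The symmetric powers of smooth varieties

### 6.1. Varieties over a curve

Let $S$ be a variety over $k$. Let $X\to\mathcal C\to S$ be smooth quasi-projective morphisms, with $\mathcal C\to S$ of relative dimension one. Define towers as before, starting from $W_0=\mathcal C$ and taking $y\colon Z\to X$ to be a morphism over $\mathcal C$. The curves $W_j$ are now only quasi-projective, which does not affect Section 2.1. Screens are still affine lines, so stability makes sense. We obtain a set of points $M(X/\mathcal C)$ over $\operatorname{Sym}^n(X/S)$.

**Lemma 6.1.**

1. *Let $X'\to X$ and $\mathcal C'\to\mathcal C$ be compatible étale maps. Consider the cycles on $X'$ for which both maps are injective on the support of the cycle and of its image, respectively. Over this open set, $M(X'/\mathcal C')$ is the pullback of $M(X/\mathcal C)$.*
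2. *$M(X/\mathcal C)$ is an open substack, smooth over $S$ and proper over $\operatorname{Sym}^n(X/S)$. It has finite diagonalizable stabilizers, and $L(N)$ is relatively ample on its coarse space for $N\gg0$.*

*Proof.* For (1), work over a strictly henselian local base. The active centers and $Z$ are finite, and their closed points lie over the support of the cycle. They therefore lift uniquely through the étale maps, once the cycle on $X'$ is specified. The same holds for $y$, for the congruences defining $\Gamma$, and for a factorization of a screen as a pullback. Thus towers, isomorphisms and stability correspond.

For (2), fix a cycle. Near its image, choose an étale map $\mathcal C\to\mathbb A^1_S$ that separates the finitely many points involved. Near each point of its support, choose relative étale coordinates for $X\to\mathcal C$, using a separate copy of $\mathbb A^{m-1}$ for each point. By (1), the construction is étale locally on $\operatorname{Sym}^n(X/S)$ a base change of $M_n$ for a suitable $F$. Propositions 4.2 and 5.3 now apply. ∎

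*Proof of Theorem 1.3(1) and Corollary 1.4.* Take $S=\operatorname{Spec}k$ in Lemma 6.1, and apply Bergh's theorem as before. This proves Theorem 1.3(1). In a smooth quasi-projective variety of positive dimension, every finite set has an open neighborhood with a smooth map to $\mathbb A^1$. The symmetric powers of these neighborhoods cover $\operatorname{Sym}^nX$, which proves the corollary. ∎

### 6.2. Projective varieties

*Proof of Theorem 1.3(2).* We may assume $\dim X\ge2$, and we may replace $X$ by a smooth projective modification. Choose a Lefschetz pencil [SGA7, Exposé XVII], and blow up its axis and its critical points. We obtain a morphism $X\to\mathbb P^1$ whose singular fibers form a simple normal crossing divisor $D_1+\dots+D_s$. Since $p\ne2$, the morphism has one of the étale local forms $z_1$, $z_1^2$ or $z_1^2z_2$ along this divisor.

Let $B$ be the set of critical values, and put $\mathcal A=[\mathbb A^1/\mathbb G_m]$. The local forms show that
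$$X\longrightarrow\mathbb P^1\times_{\mathcal A^B}\mathcal A^s \tag{6.1}$$
is smooth. Here $\mathcal A^s\to\mathcal A^B$ records the multiplicities of the fibers. Let $\pi\colon\mathbb R^s\to\mathbb R^B$ be the corresponding linear map.

*Step 1: a toroidal modification.* Choose an $S_n$-invariant regular projective subdivision of
$$\{(t_1,\dots,t_n):t_a\in\mathbb R^s_{\ge0}\}$$
such that every coordinate of $t_a-t_b$ and of $\pi(t_a)-\pi(t_b)$ has constant sign on the relative interior of each cone. Such subdivisions exist by equivariant toric resolution [AW]. Pulling back through $X^n\to\mathcal A^{sn}$ gives a projective birational morphism $\widetilde Y\to X^n$. It suffices to resolve $Y=\widetilde Y/S_n$.

*Step 2: local models.* Let $\sigma$ be a cone. Let $U_\sigma$ be its smooth affine toric variety, with torus $T=\mathbb G_m^{sn}$, and let $\widetilde Y_\sigma\subset\widetilde Y$ be the corresponding open set. Each index $a$ gives a map $U_\sigma\to\mathcal A^s$. Put
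$$X_a=X\times_{\mathcal A^s}U_\sigma,\qquad\mathcal C_a=\mathbb P^1\times_{\mathcal A^B}U_\sigma.$$
By (6.1), the morphisms $X_a\to\mathcal C_a\to U_\sigma$ are smooth.

If $t_a=t_b$ on $\sigma$, then $X_a=X_b$ canonically. If $\pi(t_a)=\pi(t_b)$ on $\sigma$, then $\mathcal C_a=\mathcal C_b$ canonically. Let $X_\sigma$ and $\mathcal C_\sigma$ be the disjoint unions with one copy for each of these equivalence classes. Let $S_\sigma\subset S_n$ be the stabilizer of $\sigma$. It is the Young subgroup determined by the equalities $t_a=t_b$.

The fiber product $\prod_aX_a$ over $U_\sigma$ is a $T$-torsor over $\widetilde Y_\sigma$. Its quotient by $S_\sigma$ is open and closed in $\operatorname{Sym}^n(X_\sigma/U_\sigma)$. The torus $T$ acts properly on this quotient, with coarse quotient $\widetilde Y_\sigma/S_\sigma$.

Restrict $M(X_\sigma/\mathcal C_\sigma)$ to this open and closed part, and take the stack quotient by $T$. By Lemma 6.1, we obtain a smooth stack
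$$M_\sigma\longrightarrow\widetilde Y_\sigma/S_\sigma$$
that is proper and birational, with $L(N)$ relatively ample on its coarse space. Its stabilizers are finite subgroup schemes of $T\times\mathbb G_m^{n-1}$.

*Step 3: gluing.* Near the closed stratum of $\widetilde Y_\sigma$, all stabilizers in $S_n$ are contained in $S_\sigma$. Hence $\widetilde Y_\sigma/S_\sigma\to Y$ is étale there, and these neighborhoods cover $Y$.

Let $\tau$ be a face of $\sigma$. Over $U_\tau$, there are étale maps $X_\sigma\to X_\tau$ and $\mathcal C_\sigma\to\mathcal C_\tau$ that identify some of the copies. We check the injectivity hypothesis of Lemma 6.1(1) near the stratum of $\sigma$.

If two points of a cycle agree in $X_\tau$, their transposition lies in the stabilizer, and hence in $S_\sigma$. They therefore already agree in $X_\sigma$.

Next suppose that two points lie on different copies in $\mathcal C_\sigma$. Then some coordinate of $\pi(t_a)-\pi(t_b)$ is positive on the interior of $\sigma$, after exchanging $a$ and $b$ if necessary. Evaluate a local equation of the corresponding critical value at the two points. The ratio of these values is regular and vanishes along the stratum, whereas it equals $1$ wherever the two points agree in $\mathcal C_\tau$. So they remain distinct in $\mathcal C_\tau$ near the stratum.

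Lemma 6.1(1) therefore identifies $M_\sigma$ with the pullback of $M_\tau$ on such a neighborhood, compatibly with the bundles $L_j$. The construction is also $S_n$-equivariant. These identifications are the identity on a dense open subscheme. Since the stacks are normal and have finite diagonal, the cocycle conditions extend uniquely from that subscheme.

The $M_\sigma$ thus glue to a smooth stack, proper and birational over $Y$, with finite diagonalizable stabilizers. The bundles $L(N)$ glue as well, so its coarse space is projective over $Y$. Bergh's theorem gives a resolution of $Y$, and hence of $\operatorname{Sym}^nX$. ∎
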